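# The Esnault–Kerz density conjecture fails for every hyperbolic curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Esnault–Kerz and Budur–Wang conjectured that local systems of geometric origin are Zariski dense in character varieties. Counterexamples were known for very general curves in small rank, and in two cases of rank two. We prove non-density in every rank $r\ge2$ on every hyperbolic curve other than $\mathbb P^1\setminus\{0,1,\infty\}$, and in every sufficiently large rank on that curve. For every smooth projective variety, we also prove that the Zariski closure of the geometric local systems with infinite monodromy contains no local system with finite monodromy.

## 1. Introduction

Let $X$ be a smooth connected complex quasi-projective variety with fundamental group $\pi$. Put
$$R=\operatorname{Hom}(\pi,\mathrm{GL}_r(\mathbb C)),\qquad M=M(X,r)=R/\!\!/\mathrm{GL}_r .$$
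We identify points of $M$ with conjugacy classes of semisimple representations. A local system is *of geometric origin* if, over a dense open subset of $X$, it is a direct summand of $R^if_*\mathbb C$ for a smooth projective morphism $f$.

Esnault and Kerz [EK, Conjecture 1.1] conjectured that these local systems are Zariski dense in $M$. A conjecture of Budur and Wang [BW] implies the same statement.

### Previous results

- Landesman and Litt [LL] disproved density for an *analytically very general* hyperbolic curve of genus $g$, in ranks $1<r<2\sqrt{g+1}$. In that range they show that every local system of geometric origin has finite monodromy.
- Lam [La] proved that a curve of genus two carries only finitely many $\mathrm{SL}_2$-local systems of geometric origin with infinite monodromy. He proved the same for four-punctured lines with unipotent local monodromy.

To my knowledge, the question was open for an arbitrary given curve, such as a projective curve of genus at least three over a number field. In large rank it was open even for very general curves.

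### New results

Call a point of $M$ *Hodge* if it underlies a polarizable complex variation of Hodge structure. Let $S\subset M$ be the set of representations that can be conjugated into $\mathrm{GL}_r(\overline{\mathbb Z})$ and all of whose Galois conjugates are Hodge. Every local system of geometric origin lies in $S$ (see [LL, §1.2]). Let $S^\infty\subset S$ be the subset with infinite monodromy.

**Theorem A.** *Let $X$ be a hyperbolic curve, projective or not.*

1. *If $X\not\cong\mathbb P^1\setminus\{0,1,\infty\}$, then for every $r\ge2$ the set $S$ is not Zariski dense in $M(X,r)$.*
2. *If $X=\mathbb P^1\setminus\{0,1,\infty\}$, the same holds for every $r\ge r_0$, where $r_0$ is an absolute constant.*

A non-hyperbolic curve has abelian fundamental group, so sums of torsion characters are dense in $M$. Hence **a smooth curve satisfies the density conjecture in all ranks if and only if it is not hyperbolic.**

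Some restriction on $r$ is necessary in (2): density holds for $r=2$, because of the hypergeometric local systems [Ka]. The ranks $3\le r<r_0$ on this one curve are not decided here.

In the projective case we prove more, in any dimension.

**Theorem B.** *Let $X$ be a smooth projective variety. The Zariski closure of $S^\infty$ in $M(X,r)$ contains no point with virtually abelian monodromy. In particular it contains no point with finite monodromy.*

**Corollary C.** *Let $X$ be any smooth projective curve of genus $g\ge2$.*

1. *Let $G\subset \mathrm{GL}_r$ be connected, reductive and nonabelian. Then the representations whose semisimplification lies in $S$ are not Zariski dense in $\operatorname{Hom}(\pi,G)$.*
2. *In the $\mathrm{SL}_2$-character variety, which has dimension $6g-6$, the closure of $S^\infty$ has dimension at most $4g-8$.*

For $g=2$, part (2) recovers Lam's finiteness theorem for a fixed curve.

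### The idea

Ghiasabadi and Reppen [GR] proved that essentially finite $\mathrm{PGL}_2$-bundles are not dense in their moduli space, in characteristic zero and genus at least two. Their key point is that finite subgroups lie, with finitely many exceptions up to conjugacy, in the normalizer of a torus. This traps finite monodromy in a proper closed subset. Jordan's theorem extends the argument to all nonabelian reductive groups [ORT].

We set a similar trap that also catches infinite monodromy. First we express Jordan's theorem by a function on $M$ that takes algebraic integer values on $S$ and is small at all unitary points. Then we show that, if $S$ were dense, almost all Galois conjugates of a generic point of $S$ would be unitary (or, in genus zero, of minimal energy). The value of the function would then be a nonzero algebraic integer with norm less than one.

## 2. An integral form of Jordan's theorem

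Embed $M\subset\mathbb C^\nu$ by finitely many trace functions $z_i=\operatorname{tr}\rho(\gamma_i)$. This embedding is defined over $\mathbb Q$. Call a regular function on $M$ *integral* if it is defined over $\mathbb Q$ and takes algebraic integer values on representations into $\mathrm{GL}_r(\overline{\mathbb Z})$.

The next lemma uses the Frobenius congruence in the manner of [Do] and [BZ].

**Lemma 2.1.** *Let $(\gamma_{ij})$ be an $m\times m$ array in $\pi$ such that $\det(\operatorname{tr}\rho(\gamma_{ij}))=0$ for all $\rho\in R$. For every prime $\ell$, the function*
$$f(\rho)=\frac1\ell\det\big(\operatorname{tr}\rho(\gamma_{ij}^{\ell})\big)$$
*is integral. If all eigenvalues of all the $\rho(\gamma_{ij})$ have modulus one, then $|f(\rho)|\le m!\,r^m/\ell$.*

*Proof.* The $\ell$-th power map is a ring endomorphism of $\overline{\mathbb Z}/\ell\overline{\mathbb Z}$. Let $\rho$ take values in $\mathrm{GL}_r(\overline{\mathbb Z})$. Writing traces as sums of eigenvalues gives $\operatorname{tr}\rho(\gamma^\ell)\equiv(\operatorname{tr}\rho(\gamma))^\ell$. Hence
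$$\det(\operatorname{tr}\rho(\gamma_{ij}^\ell))\equiv\det(\operatorname{tr}\rho(\gamma_{ij}))^\ell=0\pmod \ell .$$
The bound follows by expanding the determinant. ∎

**Proposition 2.2.** *Suppose $\rho_1\in M$ does not have virtually abelian image. Then there is an integral function $f$ with $f(\rho_1)\ne0$ and $|f|\le\frac12$ at every unitary point of $M$. Moreover, $f$ vanishes at every point with finite monodromy.*

*Proof.* Put $m=r^2+1$ and choose a prime $\ell\ge 2\,m!\,r^m$. The Zariski closure $G$ of $\rho_1(\pi)$ is reductive with nonabelian identity component. So there is a nontrivial homomorphism $\mathrm{SL}_2\to G$.

Pull back the class function $g\mapsto\operatorname{tr}(g^\ell)$ to $\mathrm{SL}_2$. The result is a virtual character whose highest weight is at least $\ell$. Its translates span the sum of the spaces of matrix coefficients of the irreducible representations occurring in it. This span has dimension at least $(\ell+1)^2\ge m$.

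There are therefore $g_1,\dots,g_m,h_1,\dots,h_m\in G$ with $\det(\operatorname{tr}((g_ih_j)^\ell))\ne0$. By Zariski density we may take $g_i=\rho_1(a_i)$ and $h_j=\rho_1(b_j)$ with $a_i,b_j\in\pi$.

For every $\rho$, the $m$ matrices $\rho(a_i)$ are linearly dependent. So Lemma 2.1 applies to $\gamma_{ij}=a_ib_j$ and gives $f$.

If $\rho$ has finite image, then $f(\rho)$ is an algebraic integer all of whose conjugates have modulus at most $\frac12$. Hence $f(\rho)=0$. ∎

Related arithmetic strengthenings of Jordan's theorem are Breuillard's height gap theorem [Br] and its proof by almost laws [CHL]. We do not need them.

## 3. Limits of Galois orbits

In this section $X$ is a hyperbolic curve, and $\mathcal H\subset M$ is the set of Hodge points. The first lemma is essentially due to Griffiths and Deligne [De]. We include the proof because we need the dependence on $r$.

**Lemma 3.1.** *The set $\mathcal H$ is compact. If $\rho\in\mathcal H$ and $\gamma$ is a loop of hyperbolic length $\lambda$, then in the Hodge metric at the base point*
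$$\|\rho(\gamma)\|\le\exp(2r^{3/2}\lambda).$$
*The local monodromy eigenvalues of $\rho$ at the punctures have modulus one.*

*Proof.* A gap in the Hodge numbers splits a variation into flat summands, whose indices can be shifted separately. So we may assume that the Hodge indices lie in $\{0,\dots,r-1\}$.

Write the Higgs field locally as $\theta=\phi\,dz$, and use Hilbert–Schmidt norms. Where $\phi\ne0$, the curvature formula for harmonic bundles [Si1, §2] gives
$$\partial_z\partial_{\bar z}\log|\phi|^2\ge |[\phi,\phi^*]|^2/|\phi|^2 .$$
Let $Y$ be the grading operator, so that $[Y,\phi]=-\phi$. Then
$$|\phi|^2=|\operatorname{tr}(Y[\phi,\phi^*])|\le r^{3/2}\,|[\phi,\phi^*]| .$$
Thus the pseudometric $|\phi|^2|dz|^2$ has curvature at most $-2r^{-3}$. By the Ahlfors–Schwarz lemma it is at most $r^3/2$ times the hyperbolic metric.

The flat connection is a metric connection plus $\theta+\theta^*$, so the bound on $\rho(\gamma)$ follows. Loops around a puncture can be made arbitrarily short. Applying the bound to these loops and their inverses gives the last assertion.

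For compactness, take a sequence in $\mathcal H$. After passing to a subsequence, the Hodge numbers are constant. Identify all the polarized Hodge structures at the base point. The representations are then bounded on generators of $\pi$. The period maps on the universal cover agree at the base point, and they are uniformly Lipschitz for an invariant metric on the period domain.

By Arzelà–Ascoli, a subsequence converges to a representation together with an equivariant horizontal holomorphic map. This is a polarized variation, and its monodromy is semisimple ([De]; see also [LL, Proposition 4.1.4]). ∎

Call a subset of $\mathbb C^\nu$ *$d$-thin* if it is covered by countably many holomorphic images of complex manifolds of dimension less than $d$. Holomorphic images of analytic sets of dimension less than $d$ are $d$-thin. We also use the following fact:

(∗) If $\Phi\colon B\to\mathbb C^\nu$ is a holomorphic map from a complex manifold, then the image of $\{b:\operatorname{rank}d\Phi_b<d\}$ is $d$-thin.

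To see this, partition that analytic set into countably many submanifolds on which $\Phi$ has constant rank, and apply the constant rank theorem.

Now let $Z\subset M$ be an irreducible closed subvariety of dimension $d\ge1$ in which $S\cap Z$ is dense. Then $Z$ is defined over $\overline{\mathbb Q}$. It has only countably many $\overline{\mathbb Q}$-subvarieties, so we can choose $x_k\in S\cap Z$ such that each proper closed one contains $x_k$ for only finitely many $k$.

Let $\mu_k$ be the uniform probability measure on the $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$-orbit of $x_k$. It is supported on the compact set $\mathcal H$. After passing to a subsequence, $\mu_k$ converges weakly to a probability measure $\mu$. We call $\mu$ a *limit measure for $Z$*. It is supported on the Hodge points of the finitely many Galois conjugates of $Z$.

**Proposition 3.2.**

1. *If $f$ is integral and $f|_Z\ne0$, then $\int\log|f|\,d\mu\ge0$.*
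2. *Every $d$-thin set is $\mu$-null.*

Part (1) is familiar from the trace problem [Sm]. Part (2) uses an auxiliary polynomial, in the spirit of [BP].

*Proof.* (1) For large $k$, the number $f(x_k)$ is a nonzero algebraic integer, so $\int\log|f|\,d\mu_k\ge0$. The function $\log|f|$ is upper semicontinuous and bounded above on $\mathcal H$. Hence
$$\int\log|f|\,d\mu\ge\limsup_k\int\log|f|\,d\mu_k\ge0 .$$

(2) Let $\mathbb D\subset\mathbb C^{d-1}$ be the closed unit polydisc, and let $\Phi$ be a holomorphic map to $\mathbb C^\nu$ defined near $\mathbb D$. It suffices to show that $A=\Phi(\frac12\mathbb D)$ is null. Reorder the coordinates so that $z_1,\dots,z_d$ are algebraically independent on $Z$.

For an integer $t\ge1$, consider polynomials in $z_1,\dots,z_d$ that have degree less than $t$ in each variable and coefficients of modulus at most $2^t$. There is a constant $C>0$, independent of $t$, such that each of them is bounded by $2^{Ct}$ on $\mathcal H\cup\Phi(\mathbb D)$. By Cauchy's estimates, the Taylor coefficients at $0$ of its composite with $\Phi$ are also bounded by $2^{Ct}$.

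Fix an integer $a\ge1$. There are $2^{t^{d+1}}$ such polynomials with coefficients in $\{0,\dots,2^t-1\}$. Divide the disc of radius $2^{Ct}$ into $2^{O_a(t)}$ cells of diameter at most $2^{-at}$. For each polynomial, record the cells containing its Taylor coefficients of total order less than $at$. There are at most $(at)^{d-1}$ such coefficients, so there are $2^{O_a(t^d)}$ possible records.

For large $t$, two polynomials have the same record. Their difference $f$ is integral and nonzero on $Z$. On $A$, summing over multi-indices $\beta$, we have
$$|f|\le 2^{-at}\sum_{\beta}2^{-|\beta|}+2^{Ct}\sum_{|\beta|\ge at}2^{-|\beta|}\le C'\,2^{(C-a/2)t},$$
where $C'$ depends only on $d$. By (1),
$$0\le\int\log_2|f|\,d\mu\le Ct+\mu(A)\,(\log_2C'-at/2).$$
Letting $t\to\infty$ gives $\mu(A)\le2C/a$. Since $a$ was arbitrary, $\mu(A)=0$. ∎

**Corollary 3.3.** *If $Z$ contains a point that is not virtually abelian, then the non-unitary Hodge points have positive $\mu$-measure.*

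*Proof.* Otherwise the function of Proposition 2.2 satisfies $\int\log|f|\,d\mu\le-\log2$. This contradicts Proposition 3.2(1). ∎

## 4. Projective varieties

### Proof of Theorem B

By the Lefschetz theorem, a positive-dimensional $X$ contains a smooth projective curve whose fundamental group surjects onto $\pi$. Restriction to this curve is a morphism of character varieties. It preserves monodromy groups and sends $S^\infty$ into $S^\infty$. So we may assume that $X$ is a curve.

**Step 1: theta loci.** Let $V_\rho$ be the holomorphic flat bundle of $\rho$. For a connected finite étale cover $q\colon Y\to X$ and a line bundle $L$ on $Y$ of degree $g(Y)-1$, put
$$\Theta(Y,L)=\{\rho\in R: H^0(Y,q^*V_\rho\otimes L)\ne0\}.$$
By Grauert's semicontinuity theorem, this is a closed analytic subset of $R$. It is invariant under conjugation, and it has two further properties.

(a) *It contains every non-unitary Hodge representation.* The Higgs field of such a variation is nonzero. By Griffiths' curvature formula, some step $F^p\subset V_\rho$ of the Hodge filtration has positive degree. Then $\chi(q^*F^p\otimes L)>0$, so there is a section. This positivity is also the starting point of [LL].

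(b) *If $\rho_0$ is semisimple and virtually abelian, then $\rho_0\notin\Theta(Y,L)$ for some $(Y,L)$.* Choose $Y$ on which $\rho_0$ is a sum of characters. Then $q^*V_{\rho_0}$ is a sum of line bundles of degree zero. Choose $L$ outside the corresponding finitely many translates of the theta divisor.

By (a) and (b), a virtually abelian Hodge point is unitary. So all Galois conjugates of a virtually abelian $\rho\in S$ are unitary. The image of $\rho$ lies in $\mathrm{GL}_r(\mathcal O_K)$ for a number field $K$ and is bounded at every archimedean place. Hence it is finite.

Thus no point of $S^\infty$ is virtually abelian. In particular $S^\infty$ is empty if $g(X)\le1$, and we may assume $g(X)\ge2$.

**Step 2: thinness.** Let $Z\subset M$ be an irreducible closed subvariety of dimension $d\ge1$ containing a virtually abelian point $\rho_0$. We claim that the non-unitary Hodge points of $Z$ form a $d$-thin set.

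The semisimple representations form a constructible subset of $R$ that surjects onto $M$. So there is a smooth irreducible locally closed $U\subset R$ of dimension $d$ that consists of semisimple representations and dominates $Z$.

The closure of $\mathrm{GL}_r\cdot U$ is the same in the Zariski and classical topologies. It is closed and invariant, so its image in $M$ is closed and equals $Z$. It therefore contains the closed orbit of $\rho_0$.

Choose $\Theta$ as in (b). Since $\Theta$ is closed, invariant and omits $\rho_0$, it does not contain $U$. Hence $\Theta\cap U$ is an analytic set of dimension less than $d$.

By (a), each non-unitary Hodge point of $Z$ lies either in the image of $\Theta\cap U$ or outside the image of $U$. The complement of the image of $U$ lies in a proper subvariety of $Z$. This proves the claim.

**Step 3: conclusion.** Suppose an irreducible component $Z$ of the closure of $S^\infty$ contains a virtually abelian point. By Step 1, $Z$ also contains points that are not virtually abelian, so $d=\dim Z\ge1$. Let $\mu$ be a limit measure for $Z$.

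Applying automorphisms of $\mathbb C$, we see that every Galois conjugate of $Z$ contains a virtually abelian point. By Step 2 and Proposition 3.2(2), the non-unitary Hodge points are $\mu$-null. This contradicts Corollary 3.3. ∎

### Proof of Corollary C, and of Theorem A for projective curves

(1) The group $\pi$ surjects onto the free group of rank two. This embeds $G^2$ in $\operatorname{Hom}(\pi,G)$. Take an irreducible component of $\operatorname{Hom}(\pi,G)$ containing $G^2$, and let $Z\subset M$ be the closure of its image.

The variety $Z$ contains the trivial representation, so $S^\infty\cap Z$ is not dense in $Z$ by Theorem B. It also contains a point that is not virtually abelian, so the points with finite monodromy are not dense in $Z$ by Proposition 2.2. Since $Z$ is irreducible, $S\cap Z$ is not dense in $Z$. This proves (1).

Taking $G=\mathrm{GL}_r$, and replacing $Z$ by an irreducible component of $M$ containing it, the same argument proves Theorem A for projective curves.

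(2) By [Hi, §7], the non-unitary Hodge points with trivial determinant correspond to Higgs bundles $L\oplus L^{-1}$ with $1\le\deg L\le g-1$. These form finitely many complex manifolds of dimension $2g-2-2\deg L$, and so of real dimension at most $4g-8$.

The map from stable Higgs bundles to the character variety is real analytic. Complexifying it locally shows that these points form a $d$-thin set for every $d>4g-8$. By Proposition 3.2(2) and Corollary 3.3, no component of the closure has such a dimension $d$. ∎

## 5. Punctured curves

From now on $X=\overline X\setminus D$ is hyperbolic, $\overline X$ has genus $g$, $|D|=n\ge1$, and $r\ge2$. The group $\pi$ is free, so $M$ is irreducible, of dimension
$$d=(2g-2+n)r^2+1.$$

The ordered local monodromy eigenvalues of a representation lie in the torus
$$T=\Big\{(\tau_{x,i})_{x\in D,\,1\le i\le r}\ :\ \prod\tau_{x,i}=1\Big\},$$
which has dimension $nr-1$. Let $T_1$ be its maximal compact subgroup.

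The map $M\to T/\mathfrak S_r^n$ is dominant. Indeed, a general $\rho$ is irreducible with regular semisimple local monodromy. Writing $S^1_x$ for a small circle around $x$, the exact sequence
$$H^1(X,\operatorname{End}\rho)\to\bigoplus_{x\in D}H^1(S^1_x,\operatorname{End}\rho)\to H^2_c(X,\operatorname{End}\rho)=\mathbb C$$
shows that the differential at $\rho$ has rank $nr-1$.

Call $\tau\in T$ *generic* if:

- the eigenvalues at each puncture are distinct, and
- for $0<s<r$, no choice of $s$ eigenvalues at each puncture has total product $1$.

Call a point of $M$ generic if its eigenvalues are generic. Generic points are irreducible and form a dense Zariski open subset.

### 5.1. Facts from nonabelian Hodge theory

Fix a generic $\tau\in T_1$. Write $\tau_{x,i}=\exp(-2\pi\sqrt{-1}\,\alpha_{x,i})$ with $\alpha_{x,i}\in[0,1)$. Let $M_\tau\subset M$ be the fibre over $\tau$, and put $\Omega=\Omega^1_{\overline X}(D)$.

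For a bundle $E$ with flags along $D$, let $P(E)$ be the sheaf of endomorphisms preserving the flags. Let $N(E)\subset P(E)$ consist of those that act as zero on the graded pieces of the flags.

We use the following standard results [Si1, Ko, BB, Y1, Y2].

**(H1)** The variety $M_\tau$ is smooth of pure dimension $2\delta=d-(nr-1)$. It is homeomorphic to the moduli space of stable parabolic Higgs bundles $(E,\theta)$ of parabolic degree zero, with full flags, weights $\alpha$, and $\theta\in H^0(N(E)\otimes\Omega)$. This moduli space is also smooth of dimension $2\delta$.

**(H2)** The fixed locus of the $\mathbb C^*$-action scaling $\theta$ is compact, and it corresponds to the Hodge points. For a Hodge point, let $(V,\nabla)$ be the Deligne extension with residue eigenvalues $\alpha$, with the flags given by the residue eigenlines ordered by weight. The Hodge filtration extends to a filtration $F$ of $V$ by subbundles. The corresponding Higgs bundle is $E=\bigoplus E^p=\operatorname{gr}_FV$, with the induced flags and $\theta=\operatorname{gr}\nabla$.

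**(H3)** The tangent space at $(E,\theta)$ is $\mathbb H^1$ of the complex
$$\operatorname{ad}\theta\colon P(E)\to N(E)\otimes\Omega .$$
This complex is its own Serre dual, and its $\mathbb H^0$ consists of the scalars.

At a Hodge point, let $P^p$ and $N^p$ be the parts of $P(E)$ and $N(E)$ that raise the grading by $p$. Each weight at a puncture belongs to exactly one graded piece, so $N^p=P^p$ for $p\ne0$. The complex in (H3) is the direct sum of the complexes
$$C^p=[P^p\to N^{p-1}\otimes\Omega].$$
Put $h^p=\dim\mathbb H^1(C^p)$. The Serre dual of $C^p$ is $C^{1-p}$. Therefore
$$\sum_p h^p=2\delta,\qquad h^p=h^{1-p},\qquad \mathbb H^0(C^p)=\mathbb H^2(C^p)=0\ \text{ for }p<0. \tag{1}$$

Call a generic Hodge point *minimal* if $h^p=0$ for all $p<0$. These are the minimal energy local systems of Wu [Wu].

### 5.2. Non-minimal points are thin

**Proposition 5.1.** *The Hodge points of $M$ that are not both generic and minimal form a $d$-thin set.*

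*Proof.* The non-generic points lie in a proper subvariety. For the others we count deformations of filtered connections, as in [Si2].

Consider all quadruples consisting of:

- a bundle $V$ of rank $r$ on $\overline X$;
- a logarithmic connection $\nabla$ on $V$, with poles along $D$;
- full flags along $D$ preserved by the residues;
- a Griffiths transverse filtration $F$ by subbundles.

They occur in countably many algebraic families. After stratifying, we may assume that each base $B$ is smooth and connected, and that the relative position of $F$ and the flag at each puncture is constant on $B$. Monodromy gives a holomorphic map $\Phi\colon B\to M$.

Suppose $b\in B$ represents the quadruple attached by (H2) to a generic non-minimal Hodge point. By (∗), it suffices to show that $\operatorname{rank}d\Phi_b<d$.

The $nr$ residue eigenvalues are functions on $B$ with constant sum $-\deg V$. So they are all stationary on a subspace $W\subset T_bB$ of codimension at most $nr-1$.

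First-order deformations of the quadruple with fixed residue eigenvalues and fixed relative positions are classified by $\mathbb H^1$ of
$$\mathcal C=\big[F^0P(V)\xrightarrow{\ \nabla\ }F^{-1}N(V)\otimes\Omega\big].$$
Indeed, the first term consists of the infinitesimal automorphisms of the bundle with its flags and filtration. The second consists of the permitted changes of connection. Hence $d\Phi_b|_W$ factors through $\mathbb H^1(\mathcal C)$.

Two filtrations of a vector space can be split simultaneously. Applying this at the punctures shows that the graded pieces of $\mathcal C$ for $F$ are the $C^p$ with $p\ge0$. Since some $h^p$ with $p<0$ is nonzero,
$$\operatorname{rank}d\Phi_b\le nr-1+\sum_{p\ge0}h^p<nr-1+2\delta=d .\qquad∎$$

### 5.3. A degree formula

Let $A$ and $B$ be sums of disjoint sets of the pieces $E^p$. Let $I_x$ and $J_x$ index their weights at $x$. A parabolic homomorphism $A\to B$ satisfies one vanishing condition at $x$ for each pair $(i,j)\in I_x\times J_x$ with $\alpha_{x,j}<\alpha_{x,i}$. Writing $\{\cdot\}$ for the fractional part, we obtain
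$$\deg\operatorname{ParHom}(A,B)=\operatorname{rk}A\,\operatorname{pardeg}B-\operatorname{rk}B\,\operatorname{pardeg}A-\sum_{x}\sum_{I_x\times J_x}\{\alpha_{x,j}-\alpha_{x,i}\}. \tag{2}$$

For a generic non-unitary Hodge point, number the nonzero pieces $E^0,\dots,E^w$, where $w\ge1$. Both $E^0$ and $E^{<w}=\bigoplus_{p<w}E^p$ are $\theta$-invariant. Stability gives
$$\operatorname{pardeg}E^0<0,\qquad \operatorname{pardeg}E^{<w}<0,\qquad\operatorname{pardeg}E^w>0. \tag{3}$$

## 6. Proof of Theorem A for punctured curves

Suppose that $S$ is dense in $M$. Choose points $x_k$ and a limit measure $\mu$ for $Z=M$, as in §3. By Propositions 3.2(2) and 5.1,

$$\mu\text{-almost every point is a generic minimal Hodge point.} \tag{4}$$

We derive a contradiction in three cases.

### 6.1. Positive genus

Here minimal points are unitary, as shown in [Wu]. We recall the argument.

At a non-unitary point, $C^{-w}$ is the single bundle $\operatorname{ParHom}(E^w,E^0)$, placed in degree zero. By (2) and (3), this bundle has negative degree. Since $g\ge1$, Riemann–Roch gives $h^{-w}>0$. So the point is not minimal.

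By (4), almost every point is therefore unitary. This contradicts Corollary 3.3.

### 6.2. Genus zero with at least four punctures

Minimal points need not be unitary in genus zero. We use instead that they lie in compact components of the real locus [Wu], and that certain simple loops then have eigenvalues of modulus one. The latter phenomenon was found by Deroin–Tholozan [DT] and Tholozan–Toulisse [TT]. We prove what we need.

The map $\iota\colon\rho\mapsto\bar\rho^{\vee}$ is an antiholomorphic involution of $M_\tau$. Its fixed locus $M_\tau^\iota$ is a real manifold of dimension $2\delta$. It contains every point that preserves a nondegenerate Hermitian form, and in particular every Hodge point.

**Lemma 6.1.** *The connected component of $M_\tau^\iota$ through a minimal point is compact.*

*Proof.* By (1), $h^0=\delta$ at a minimal point. So the component of the $\mathbb C^*$-fixed locus through this point is a compact complex manifold of dimension $\delta$. By (H1) and (H2), it injects continuously into $M_\tau^\iota$. By invariance of domain the image is open. Being also compact and connected, it is a connected component. ∎

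Write $\pi=\langle c_1,\dots,c_n\mid c_1\cdots c_n=1\rangle$, where the $c_i$ are loops around the punctures. Put
$$c=c_1c_2,\qquad\gamma_k=c^kc_2c^{-k}c_3\quad(k\ge0).$$

**Lemma 6.2.** *For $\mu$-almost every $\rho$, all eigenvalues of all the $\rho(\gamma_k)$ have modulus one.*

*Proof.* Fix $k$ and put
$$(c'_1,\dots,c'_n)=(c^kc_1c^{-k},\ c^kc_2c^{-k},\ c_3,\dots,c_n).$$
This is the image of $(c_1,\dots,c_n)$ under an automorphism of $\pi$, and $\gamma_k=c_2'c_3'$.

Let $\pi'=\langle c_2',c_3'\rangle$ and $\pi''=\langle c_1',c_4',\dots,c_n'\rangle$. Since $n\ge4$, each is a free factor of $\pi$ of rank at least two. So outside a proper subvariety of $M$, which is $\mu$-null, both $\rho|_{\pi'}$ and $\rho|_{\pi''}$ are irreducible.

Take such a $\rho$ that is generic and minimal, and let $h$ be its polarizing Hermitian form. Let $H$ act by $\log|\lambda|$ on the generalized $\lambda$-eigenspace of $\rho(\gamma_k)$. The generalized eigenspaces for $\lambda$ and $\lambda'$ are $h$-orthogonal unless $\lambda\bar\lambda'=1$. Hence, for real $t$, the operator $e^{tH}$ preserves $h$. It also commutes with $\rho(\gamma_k)$.

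Conjugate $\rho(c_2')$ and $\rho(c_3')$ by $e^{tH}$, and leave the other $\rho(c_i')$ unchanged. The relation is preserved, so this defines a path $\rho_t$ in $M_\tau^\iota$. By Lemma 6.1, for $u\in\pi'$ and $v\in\pi''$ the function
$$t\longmapsto\operatorname{tr}\rho_t(uv)=\operatorname{tr}\big(e^{tH}\rho(u)e^{-tH}\rho(v)\big)$$
is bounded on $\mathbb R$.

By Burnside's theorem, the $\rho(u)$ span the full matrix algebra, and so do the $\rho(v)$. Thus $\operatorname{Ad}(e^{tH})$ is bounded. Since $H$ is diagonalizable with real eigenvalues, it is scalar. Finally $|\det\rho(\gamma_k)|=1$, so $H=0$. ∎

Apply the Cayley–Hamilton theorem to $\operatorname{Ad}\rho(c)$. It shows that, for every $\rho$, the sequence $\operatorname{tr}\rho(\gamma_k)$ satisfies a linear recurrence of order $r^2$. Hence
$$\det\big(\operatorname{tr}\rho(\gamma_{i+j})\big)_{0\le i,j\le r^2}=0 .$$

Put $m=r^2+1$ and choose a prime $\ell\ge2\,m!\,r^m$. Let $f$ be the function of Lemma 2.1 for the array $(\gamma_{i+j})$. It is integral, and by Lemma 6.2 we have $|f|\le\frac12$ almost everywhere. To contradict Proposition 3.2(1), it remains to show that $f\neq0$.

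The elements $c,c_2,c_3$ are part of a free basis of $\pi$. So we may choose $\rho$ with $\rho(c)=\operatorname{diag}(2,1,\dots,1)$, and with $\rho(c_2)$ and $\rho(c_3)$ invertible matrices with positive entries. Expanding the trace as a sum of products of entries gives
$$\operatorname{tr}\rho(\gamma_k^\ell)=\sum_{e=-\ell}^{\ell}a_e\,2^{ek},$$
where every $a_e$ is positive and independent of $k$.

The matrix $(\operatorname{tr}\rho(\gamma_{i+j}^\ell))$ is therefore $\sum_e a_ev_ev_e^{\mathsf T}$, where $v_e=(2^{ei})_{0\le i\le r^2}$. Since $2\ell+1\ge m$, these Vandermonde vectors span $\mathbb R^m$. So the matrix is positive definite, and $f(\rho)\ne0$.

This completes the proof of Theorem A(1).

### 6.3. The thrice-punctured line

Here we show that, in large rank, minimal points are unitary unless their local eigenvalues are unusually badly distributed.

Let $\psi(t)=\{t\}-\frac12$. This function is odd on $\mathbb R\setminus\mathbb Z$. For $\tau\in T_1$, put
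$$u_{x,i}=\sum_{j\ne i}\psi(\alpha_{x,j}-\alpha_{x,i}).$$
Let $\mathcal B\subset T_1$ be the set where $|u_{x,i}|>r/12$ for some $(x,i)$.

**Lemma 6.3.** *The eigenvalues of a generic minimal non-unitary point lie in $\mathcal B$. The Haar measure $\varepsilon$ of $\mathcal B$ is at most $6r\,e^{-r/72}$.*

*Proof.* At a minimal point, (1) shows that all hypercohomology of $C^p$ vanishes for $p<0$. Since $\Omega\cong\mathcal O(1)$, this gives
$$H^1(P^p)\cong H^1(P^{p-1}(1))\qquad(p<0).$$
On $\mathbb P^1$, vanishing of $H^1$ is preserved by twisting with $\mathcal O(1)$. By induction from very negative $p$, we get $H^1(P^p)=0$ for all $p<0$.

The bundle $\operatorname{ParHom}(E^w,E^{<w})$ is a direct summand of $\bigoplus_{p<0}P^p$, so its Euler characteristic is nonnegative. Put $s=\operatorname{rk}E^w$. Then the degree of this bundle is at least $-s(r-s)$.

Let $I_x$ index the weights of $E^w$ at $x$. By (2) and (3),
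$$\sum_x\ \sum_{i\in I_x,\ j\notin I_x}\{\alpha_{x,j}-\alpha_{x,i}\}<s(r-s).$$
Hence, at one of the three punctures,
$$\sum_{i\in I_x,\ j\notin I_x}\psi(\alpha_{x,j}-\alpha_{x,i})<-\frac{s(r-s)}6 .$$
Since $\psi$ is odd, the left side equals both $\sum_{i\in I_x}u_{x,i}$ and $-\sum_{i\notin I_x}u_{x,i}$. Using the sum with fewer terms, we find $i$ with
$$|u_{x,i}|>\max(s,r-s)/6\ge r/12 .$$

Under Haar measure, the $r$ weights at one puncture are independent and uniform. Given $\alpha_{x,i}$, the variable $u_{x,i}$ is thus a sum of $r-1$ independent variables, each uniform on $[-\frac12,\frac12]$. Hoeffding's inequality gives $\Pr(|u_{x,i}|>r/12)\le2e^{-r/72}$. Summing over the $3r$ pairs $(x,i)$ gives the bound. ∎

**Equidistribution of the eigenvalues.** Order the local eigenvalues of each $x_k$ to obtain $\tau_k\in T_1$. By Lemma 3.1 and Kronecker's theorem, $\tau_k$ is a torsion point. After passing to a subsequence, the uniform measures on the Galois orbits of $(x_k,\tau_k)$ converge to a measure $\tilde\mu$ on $\mathcal H\times T_1$. Its first marginal is $\mu$.

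Its second marginal is Haar measure. Indeed, $M\to T/\mathfrak S_r^3$ is dominant, so each proper algebraic subgroup of $T$ contains $\tau_k$ for only finitely many $k$. For a nontrivial character $\chi$ of $T$, the order $N_k$ of $\chi(\tau_k)$ therefore tends to infinity. The mean of the conjugates of $\chi(\tau_k)$ has modulus at most $1/\varphi(N_k)$, where $\varphi$ is Euler's function. This tends to zero.

**The auxiliary function.** For $(\rho,\tau)\in M\times T$, write $a_i$ and $b_i$ for the coordinates of $\tau$ at the first two punctures. Define
$$y=\operatorname{tr}\Big(\prod_{i\ge2}(\rho(c_1)-a_i)\prod_{j\ge2}(\rho(c_2)-b_j)\Big),$$
$$\Delta=\prod_{i\ge2}(a_1-a_i)(b_1-b_i),\qquad f=y\,(\Delta-y).$$
The function $f$ is defined over $\mathbb Q$, and each $f(x_k,\tau_k)$ is an algebraic integer.

Suppose $\rho$ is generic with eigenvalues $\tau$. Let $p_i$ and $q_j$ be the rank one eigenprojectors of $\rho(c_1)$ and $\rho(c_2)$. Then $y=\Delta\operatorname{tr}(p_1q_1)$.

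The condition that $\operatorname{tr}(p_iq_j)\notin\{0,1\}$ for all $i,j$ defines a Zariski open subset of $M$. It is nonempty: if the two eigenbases are related by the discrete Fourier matrix, all these traces equal $1/r$. So $f(x_k,\tau_k)\ne0$ for large $k$. The proof of Proposition 3.2(1) now gives
$$\int\log|f|\,d\tilde\mu\ge0. \tag{5}$$

**The contradiction.** We use three estimates, in which $C$ denotes an absolute constant.

- Almost every $(\rho,\tau)$ with $\tau\notin\mathcal B$ has $\rho$ unitary, by (4) and Lemma 6.3. The projectors are then orthogonal, so $\operatorname{tr}(p_1q_1)\in[0,1]$. Hence $|f|\le|\Delta|^2/4$.
- On all of $\mathcal H\times T_1$, Lemma 3.1 gives $\log|f|\le Cr^{5/2}$.
- Under Haar measure, $\log|\Delta|$ is a sum of $2(r-1)$ terms, each distributed like $\log|1-\zeta|$ for $\zeta$ uniform on the unit circle. So it has mean zero and $L^2$-norm at most $Cr$. By Cauchy–Schwarz,
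$$\int_{T_1\setminus\mathcal B}\log|\Delta|=-\int_{\mathcal B}\log|\Delta|\le Cr\sqrt\varepsilon .$$

Combining these with (5), we obtain
$$0\le-(1-\varepsilon)\log4+2Cr\sqrt\varepsilon+Cr^{5/2}\varepsilon .$$
Since $\varepsilon\le6re^{-r/72}$, the right side tends to $-\log4$ as $r\to\infty$. This is a contradiction for all sufficiently large $r$, which proves Theorem A(2). ∎
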